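\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{facts}[theorem]{Standard facts}
\newtheorem{triangles}[theorem]{Standard triangles}

\newcommand{\cE}{\mathscr{E}}\newcommand{\cH}{\mathscr{H}}\newcommand{\cO}{\mathscr{O}}
\newcommand{\cQ}{\mathscr{Q}}\newcommand{\cR}{\mathscr{R}}
\newcommand{\sA}{\mathsf{A}}\newcommand{\sB}{\mathsf{B}}\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}\newcommand{\sP}{\mathsf{P}}\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}\newcommand{\sU}{\mathsf{U}}\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}\newcommand{\sX}{\mathsf{X}}\newcommand{\sY}{\mathsf{Y}}
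\newcommand{\bC}{\mathbb{C}}\newcommand{\bD}{\mathbb{D}}\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}\newcommand{\bP}{\mathbb{P}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Db}{\mathsf{D}^b}
\newcommand{\Hom}{\mathsf{Hom}}\newcommand{\Ext}{\mathsf{Ext}}\newcommand{\End}{\mathsf{End}}
\newcommand{\add}{\mathsf{add}}\newcommand{\thick}{\mathsf{thick}}
\newcommand{\Costab}{\mathsf{Costab}}
\renewcommand{\geq}{\geqslant}\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}\renewcommand{\epsilon}{\varepsilon}

\title[Co-t-structures for del Pezzo surfaces]{Classification of co-slicings and co-t-structures for del Pezzo surfaces and hereditary algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J\o rgensen and Pauksztello determined the co-slicings, the co-t-structures and the co-stability manifold of the Kronecker algebra, or equivalently of the projective line. We do the same for every complex del Pezzo surface, every finite-dimensional hereditary algebra over an algebraically closed field and every weighted projective line. The case of surfaces rests on two geometric theorems: on a del Pezzo surface, the indecomposable summands of a presilting complex form an exceptional collection, and every admissible subcategory is generated by an exceptional collection. The second extends Pirozhkov's theorem for the projective plane.
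\end{abstract}

\maketitle

\section*{Introduction}

Co-t-structures were introduced by Bondarko \cite{Bondarko} and Pauksztello \cite{Pauksztello}. The bounded ones correspond to silting subcategories \cite{MSSS}, and those bounded on one side admit a similar description \cite{SZ}. At the other extreme, the stable ones are the semiorthogonal decompositions with two terms. A list of all co-t-structures in a triangulated category must therefore include a list of its silting subcategories and a list of its admissible subcategories.

J\o rgensen and Pauksztello \cite{JP} obtained such a list for the Kronecker algebra, whose bounded derived category is that of $\bP^1$. Their tool was the notion of a generalised co-slicing, modelled on the t-stabilities of \cite{GKR}. They proved that every co-slicing is coarser than one built from an exceptional pair, that the non-trivial co-t-structures fall into four families, and that the co-stability manifold consists of countably many copies of $\bC^2$.

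We extend all three results from the projective line to all Fano varieties of dimension two, and from the Kronecker algebra to all hereditary algebras. Let $\bK$ be an algebraically closed field, and let $\sT$ be the bounded derived category of one of the following:
\begin{enumerate}[(a)]
\item coherent sheaves on a smooth del Pezzo surface $S$, with $\bK=\bC$;
\item finitely generated modules over a finite-dimensional hereditary $\bK$-algebra;
\item coherent sheaves on a weighted projective line over $\bK$.
\end{enumerate}
Write $n$ for the rank of $K_0(\sT)$. In case (a), $n=12-K_S^2$.

\begin{introtheorem}\label{thm:A}
Once its zero co-slices are discarded, every co-slicing of $\sT$ is coarser than an exceptional co-slicing, that is, one whose co-slices are given by the suspensions of the members of a full exceptional collection.
\end{introtheorem}

In the next statement, $(-)^+$ is closure under extensions and direct summands.

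\begin{introtheorem}\label{thm:B}
Every co-t-structure in $\sT$ is induced by an exceptional co-slicing. More precisely, take a full exceptional collection $(E_1,\dots,E_n)$ and integers $0\leq k\leq l\leq n$ such that $E_{k+1}\oplus\dots\oplus E_l$ has no self-extensions of positive degree, and put
\[
\sY=\thick(E_1,\dots,E_k),\quad \sC=\add(E_{k+1},\dots,E_l),\quad \sX=\thick(E_{l+1},\dots,E_n).
\]
The triples $(\sX,\sC,\sY)$ so obtained are in bijection with the co-t-structures $(\sA,\sB)$ in $\sT$, by means of
\begin{equation}\label{eq:AB}
\sA=\Big(\sX\cup\bigcup_{p\leq 0}\Sigma^p\sC\Big)^+,\qquad
\sB=\Big(\sY\cup\bigcup_{p\geq 1}\Sigma^p\sC\Big)^+ .
\end{equation}
\end{introtheorem}

The pair $(k,l)$ divides the non-trivial co-t-structures into $\binom{n+2}{2}-2$ families. For $\bP^1$ these are the four families of \cite{JP}. For $n\geq3$ some of them are neither stable nor bounded on either side.

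\begin{introtheorem}\label{thm:C}
The co-stability manifold of $\sT$ is homeomorphic to a disjoint union of copies of $\bC^n$, one for each full exceptional collection up to reordering and (de)suspension of its members. For a del Pezzo surface there are countably infinitely many copies.
\end{introtheorem}

We deduce these theorems formally from two properties of $\sT$. In cases (b) and (c) the properties are known; see \cite{AI,Elagin,HR,HK,Robotis}. Most of our work goes into proving them in case (a), where they read as follows.

\begin{introtheorem}\label{thm:D}
Let $S$ be a smooth complex del Pezzo surface.
\begin{enumerate}[(i)]
\item If $X\in\Db(S)$ satisfies $\Hom(X,\Sigma^pX)=0$ for all $p>0$, then its pairwise non-isomorphic indecomposable summands can be ordered into an exceptional collection.
\item Every admissible subcategory of $\Db(S)$ is generated by an exceptional collection.
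\end{enumerate}
\end{introtheorem}

The closest predecessor of (i) is the work of Kuleshov and Orlov. They showed that exceptional objects of $\Db(S)$ are suspensions of sheaves and that rigid vector bundles are sums of exceptional ones \cite[Propositions 2.9, 2.10 and Theorem 5.2]{KO}. We borrow their two main tools, restriction to an anticanonical curve and Mukai's lemma.

Pirozhkov \cite{Pirozhkov} proved (ii) for $\bP^2$. For the other del Pezzo surfaces he proved the weaker statement that there are no phantom subcategories. To our knowledge (ii) was open for all of these, including $\bP^1\times\bP^1$. The starting point of our proof is his: project a skyscraper sheaf to the two terms of a decomposition, control the projections on an anticanonical curve by a theorem of Addington \cite{Addington}, and estimate their self-extensions. We add a dichotomy valid in every degree: either one of the projections satisfies the hypothesis of (i), or they sweep out a conic bundle. We then treat the second case by locating an exceptional sheaf in each singular fibre. Some hypothesis on $S$ is needed, since Krah \cite{Krah} found a phantom on the blow-up of $\bP^2$ in ten general points. We also show that Theorem~\ref{thm:B} fails for every weak del Pezzo surface which is not del Pezzo.

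Sections~\ref{sec:prelim} and \ref{sec:basic} are formal. Sections~\ref{sec:recap}--\ref{sec:stable} prove Theorem~\ref{thm:D}. Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections~\ref{sec:coslicings}, \ref{sec:cot} and \ref{sec:manifold}, respectively.

\smallskip
\noindent{\bf Notation.} Subcategories are full and closed under isomorphism. The suspension is $\Sigma$. We put $\Hom^p(x,y)=\Hom(x,\Sigma^py)$ and write $\Hom^*(x,y)$ for the graded space formed by these. The Euler form is $\chi$, and
\[ e(x):=\dim\Hom^1(x,x). \]
The subcategory $\sX*\sY$ consists of the objects $t$ admitting a triangle $x\to t\to y\to\Sigma x$ with $x\in\sX$ and $y\in\sY$. We usually omit the last arrow of a triangle. We put $\sX^\perp=\{t\mid\Hom(\sX,t)=0\}$ and define ${}^\perp\sX$ dually. To generate a subcategory means to generate it as a thick subcategory.

\section{Co-t-structures, co-slicings and exceptional collections}\label{sec:prelim}

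In this section and the next, $\sT$ is any essentially small $\bK$-linear triangulated category with split idempotents in which every $\Hom^*(x,y)$ is finite-dimensional. In particular, $\sT$ is Krull--Schmidt. We follow the conventions of \cite{JP}.

\begin{definition}
A \emph{co-t-structure} is a pair $(\sA,\sB)$ of additive subcategories, closed under summands, such that $\Sigma^{-1}\sA\subseteq\sA$, $\Sigma\sB\subseteq\sB$, $\Hom(\sA,\sB)=0$ and $\sT=\sA*\sB$. Its \emph{co-heart} is $\sA\cap\Sigma^{-1}\sB$. It is \emph{bounded below} if $\bigcup_p\Sigma^p\sA=\sT$, \emph{bounded above} if $\bigcup_p\Sigma^p\sB=\sT$, and a \emph{stable t-structure} if $\Sigma\sA=\sA$.
\end{definition}

One has $\sA={}^\perp\sB$ and $\sB=\sA^\perp$, so both are closed under extensions. A subcategory or object $\sS$ is \emph{partial silting}, or presilting, if $\Hom^p(\sS,\sS)=0$ for all $p>0$. It is \emph{silting} if it also generates $\sT$. Co-hearts are partial silting, and so is the zero object.

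\begin{definition}\label{def:coslicing}
A \emph{co-slicing} $(\Phi,\cQ)$ consists of a linearly ordered set $\Phi$ with an automorphism $\lambda$, and additive subcategories $\cQ(\phi)$, $\phi\in\Phi$, closed under extensions and summands, such that:
\begin{enumerate}
\item $\lambda(\phi)\geq\phi$ and $\Sigma\cQ(\phi)=\cQ(\lambda(\phi))$;
\item $\Hom(\cQ(\phi),\cQ(\psi))=0$ whenever $\phi<\psi$;
\item every object lies in $\cQ(\phi_1)*\dots*\cQ(\phi_m)$ for some $\phi_1<\dots<\phi_m$.
\end{enumerate}
The objects of the \emph{co-slice} $\cQ(\phi)$ are \emph{semistable of phase $\phi$}. The co-slicing is \emph{essential} if no co-slice is zero. A co-slicing $(\Psi,\cR)$ is \emph{coarser} than $(\Phi,\cQ)$ if there is a weakly increasing surjection $r\colon\Phi\to\Psi$ which commutes with the automorphisms and satisfies $\cR(\psi)=(\bigcup_{r(\phi)=\psi}\cQ(\phi))^+$ for all $\psi$.
\end{definition}

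If $\Phi=\Phi_-\sqcup\Phi_+$ with $\Phi_-<\Phi_+$, then the subcategories $(\bigcup_{\phi\in\Phi_-}\cQ(\phi))^+$ and $(\bigcup_{\phi\in\Phi_+}\cQ(\phi))^+$ form a co-t-structure, said to be \emph{induced} by the co-slicing \cite[Section 2]{JP}.

A triangulated subcategory is \emph{admissible} if its inclusion has both adjoints. A \emph{semiorthogonal decomposition} is an expression $\sT=\sT_1*\dots*\sT_m$ with each $\sT_a$ triangulated and $\Hom(\sT_a,\sT_b)=0$ for $a<b$. In this situation
\begin{equation}\label{eq:orth}
\sT_a=\Big(\bigcup_{b<a}\sT_b\Big)^\perp\cap{}^\perp\Big(\bigcup_{b>a}\sT_b\Big).
\end{equation}
An \emph{exceptional collection} is a sequence $(E_1,\dots,E_m)$, possibly empty, with $\Hom^*(E_i,E_i)=\bK$ and $\Hom^*(E_i,E_{i'})=0$ for $i>i'$. It is \emph{full} if it generates $\sT$. The subcategory generated by an exceptional collection is admissible and consists of the iterated extensions of the objects $\Sigma^pE_i$; see \cite{BK} and \cite[Section 1.4]{Huybrechts}. The Euler form shows that the classes $[E_i]$ are linearly independent in $K_0(\sT)$, so those of a full collection form a basis.

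The two properties mentioned in the introduction are the following.
\begin{enumerate}
\item[(E1)] The pairwise non-isomorphic indecomposable summands of any partial silting object can be ordered into an exceptional collection.
\item[(E2)] Both terms of any stable t-structure are generated by exceptional collections.
\end{enumerate}

\section{Basic properties}\label{sec:basic}

\begin{lemma}\label{lem:E}
Suppose that $\sT$ satisfies \textup{(E1)} and \textup{(E2)}. Then $\sT$ has a full exceptional collection, and:
\begin{enumerate}[(i)]
\item every additive, summand-closed partial silting subcategory has the form $\add(E_1,\dots,E_m)$ for an exceptional collection $(E_1,\dots,E_m)$;
\item every term of a semiorthogonal decomposition is generated by an exceptional collection.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying (E2) to $(\sT,0)$ gives a full exceptional collection, and its length bounds the length of all others. By (E1), the subcategory in (i) then has finitely many indecomposable objects, and (E1) applies to their sum.

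For (ii), $\sT'=\sT_a*\dots*\sT_m$ is a term of a stable t-structure, hence admissible by (E2). Both inclusions $\sT_a\subseteq\sT'\subseteq\sT$ have right adjoints. So $(\sT_a,\sT_a^\perp)$ is a stable t-structure, and (E2) applies again.
\end{proof}

The next lemma is the reordering argument of \cite[Sections 7 and 8]{Costability}.

\begin{lemma}\label{lem:sort}
Let $(\Phi,\cQ)$ satisfy Definition~\ref{def:coslicing}, except perhaps for \textup{(3)}, and let $I\subseteq\Phi$. Any iterated extension of objects of the $\cQ(\phi)$, $\phi\in I$, lies in $\cQ(\phi_1)*\dots*\cQ(\phi_m)$ for some $\phi_1<\dots<\phi_m$ in $I$.
\end{lemma}

\begin{proof}
If $\psi<\phi$ then $\psi<\lambda(\phi)$, so $\Hom^1(\cQ(\psi),\cQ(\phi))=0$. Hence $\cQ(\phi)*\cQ(\psi)\subseteq\cQ(\psi)*\cQ(\phi)$. Since $*$ is associative, we can sort the factors and then merge those of equal phase.
\end{proof}

We now separate the bounded part of a co-t-structure from its stable part.

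\begin{proposition}\label{prop:three}
Let $(\sA,\sB)$ be a co-t-structure with co-heart $\sC$, and suppose that $\sM=\thick(\sC)$ is admissible. Put $\sX=\bigcap_p\Sigma^p\sA$ and $\sY=\bigcap_p\Sigma^p\sB$. Then $\sT=\sX*\sM*\sY$ is a semiorthogonal decomposition.
\end{proposition}

\begin{proof}
The subcategories $\sX$ and $\sY$ are triangulated. Both $\bigcup_p\Sigma^p\sA$ and $\bigcup_p\Sigma^p\sB$ are thick and contain $\sC$, so they contain $\sM$. This gives the required vanishing of morphisms.

An object $a\in\sA$ has a triangle $a'\to a\to c$ with $a'\in\Sigma^{-1}\sA$ and $c\in\Sigma^{-1}\sB$. As $c$ is an extension of $\Sigma a'$ by $a$, it lies in $\sC$. If $\Hom(a,\sC)=0$, then $a$ is a summand of $a'$. Thus
\begin{equation}\label{eq:strip}
t\in\Sigma^p\sA\ \text{ and }\ \Hom^p(t,\sC)=0\quad\Longrightarrow\quad t\in\Sigma^{p-1}\sA .
\end{equation}
Given $a\in\sA$, choose a triangle $x\to a\to m$ with $x\in{}^\perp\sM$ and $m\in\sM$. For $p>0$ we have $\Hom^p(m,\sC)\cong\Hom^p(a,\sC)=0$. Since $m\in\Sigma^p\sA$ for large $p$, repeated use of \eqref{eq:strip} gives $m\in\sA$. Then $x\in\Sigma^{-1}\sA*\sA=\sA$, and \eqref{eq:strip} gives $x\in\sX$. Hence $\sA\subseteq\sX*\sM$. Dually $\sB\subseteq\sM*\sY$, and so $\sT=\sA*\sB=\sX*\sM*\sY$.
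\end{proof}

Finally we record a well-known form of Mukai's lemma; compare \cite{Mukai,KO}.

\begin{lemma}\label{lem:Mukai}
Let $x'\to x\to x''$ be a triangle with $\Hom(x',x'')=0$ and $\Hom^2(x'',x')=0$. Then $e(x)\geq e(x')+e(x'')$.
\end{lemma}

\begin{proof}
Consider the vector space of morphisms $(f',f,f'')$ from the triangle to its suspension. Since $\Hom^2(x'',x')=0$, every pair $(f',f'')$ is compatible with the connecting morphisms and so extends to such a triple. If $f=0$, then $f'$ factors through a morphism $x'\to x''$ and $f''$ factors through a morphism $\Sigma x'\to\Sigma x''$, so both vanish. The space of triples therefore embeds in $\Hom^1(x,x)$ and maps onto $\Hom^1(x',x')\oplus\Hom^1(x'',x'')$.
\end{proof}

\section{Recapitulation on del Pezzo surfaces}\label{sec:recap}

In Sections~\ref{sec:recap}--\ref{sec:stable}, $S$ is a smooth complex projective surface with $-K_S$ ample, $\omega$ is its canonical bundle, and $\Db(S)$ is its bounded derived category of coherent sheaves. The \emph{degree} of a divisor $D$ is $-K_S\cdot D$. We write $\cO_x$ for a skyscraper sheaf, $\cH^i(X)$ for the cohomology sheaves of $X$, and $X^\vee$ for its derived dual. Pull-backs and push-forwards are derived.

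\begin{facts}\label{facts:S}
See \cite[Chapter 8]{Dolgachev} for the geometry and \cite{Huybrechts} for derived categories.
\begin{enumerate}
\item We have $\Hom^p(X,Y\otimes\omega)\cong\Hom^{2-p}(Y,X)^*$. A torsion sheaf $F$ has $\chi(F,F)=-c_1(F)^2$. The class $[\cO_x]\in K_0(S)$ is independent of $x$. A point $x$ lies in the support of $X$ if and only if $\Hom^*(X,\cO_x)\neq0$.
\item There are finitely many $(-1)$-curves. An integral curve of degree one is a $(-1)$-curve, unless $K_S^2=1$ and it belongs to $|{-K_S}|$. The system $|{-K_S}|$ has positive dimension, and its general member is a smooth connected curve of genus one. It has no base point if $K_S^2>1$. If $K_S^2=1$ it has one, which lies on no $(-1)$-curve.
\item If $D$ is an integral curve of degree two with $D^2=0$, then $|D|$ is the set of fibres of a conic bundle $S\to\bP^1$. Each singular fibre is the sum of two $(-1)$-curves meeting in a point.
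\item If $L$ is a line bundle on a $(-1)$-curve, then $L$ is exceptional. Both orthogonals of $\thick(L)$ are equivalent to $\Db(S')$, where $S'$ is the del Pezzo surface obtained by contracting the curve \cite{Orlov}.
\item Both terms of a stable t-structure in $\Db(S)$ are admissible \cite{BK}.
\item Every exceptional collection in $\Db(S)$ is part of a full one \cite[Theorem 6.11]{KO}. By mutation, both orthogonals of the subcategory it generates are therefore generated by exceptional collections. Any two full exceptional collections are related by mutations and (de)suspensions \cite{KO}.
\end{enumerate}
\end{facts}

We call a smooth curve $C\in|{-K_S}|$ \emph{good} if it passes through no intersection point of two distinct $(-1)$-curves, and we write $j\colon C\to S$ for the inclusion. We call $x\in C$ \emph{general} if it lies on no integral curve of degree one other than $C$. By (2), a general member of $|{-K_S}|$ is good, and all but finitely many of its points are general.

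\begin{facts}\label{facts:C}
Let $C$ be a smooth projective curve of genus one.
\begin{enumerate}
\item An indecomposable object of $\Db(C)$ is a suspension of a semistable sheaf, which is either locally free or supported at a point. The semistable sheaves of a given slope in $\mathbb{Q}\cup\{\infty\}$ form an exact abelian subcategory, equivalent to the category of torsion sheaves \cite{Atiyah,BB}. Consequently an indecomposable sheaf has endomorphism ring $\bC[t]/(t^m)$ for some $m\geq1$, with $\ker t^i=\operatorname{im}t^{m-i}$ for $0\leq i\leq m$. It is stable if $m=1$.
\item If an exact $\bC$-linear autoequivalence $\Theta$ of $\Db(C)$ satisfies $\Theta\cO_x\cong\Sigma^p\cO_y$ for some points $x,y$, then there is an automorphism $\sigma$ of $C$ with $\Theta\cO_z\cong\Sigma^p\cO_{\sigma z}$ for all $z$. Indeed, for $z\neq x$ the object $\Theta\cO_z$ is orthogonal to $\cO_y$ and has endomorphism ring $\bC$, so it is a suspended skyscraper. Morphisms from the suspended vector bundle $\Theta\cO_C$ show that the suspension is $\Sigma^p$. Now apply \cite[Theorem 5.14 and Corollary 5.23]{Huybrechts}.
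\end{enumerate}
\end{facts}

The following lemma recovers a complex with few self-extensions from its restriction to a good curve $C$. Estimates like (i) are used in \cite{KO} and \cite[Section 2]{Pirozhkov}.

\begin{lemma}\label{lem:restrict}
Let $X\in\Db(S)$ satisfy $e(X)\leq1$, and put $H^i=\cH^i(X)$.
\begin{enumerate}[(i)]
\item We have $e(H^i)\leq1$, and $H^i$ has no non-zero subsheaf of finite length.
\item Suppose that at most one cohomology sheaf of $j^*X$ has positive rank. Then $j^*H^i\cong\cH^i(j^*X)$ for all $i$. If this sheaf is zero, then $H^i=0$. If it has finite length $d>0$, then $H^i$ is pure of dimension one, its support does not contain $C$, and $c_1(H^i)$ has degree $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\Ext^p$ between sheaves vanishes for $p>2$, Lemma~\ref{lem:Mukai} applies to truncation triangles and gives $e(X)\geq\sum_ie(H^i)$. Let $T$ be the largest subsheaf of finite length in $H=H^i$. Then $T\otimes\omega\cong T$ and $\Hom(T,H/T)=0$, so $\Ext^2(H/T,T)=0$ by Serre duality. Hence $e(T)\leq e(H)\leq1$. But $\chi(T,T)=0$ and Serre duality give $e(T)=2\dim\End(T)$. So $T=0$.

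(ii) There are exact sequences
\[ 0\to L_0j^*H^i\to\cH^i(j^*X)\to L_1j^*H^{i+1}\to0, \]
and $L_1j^*H^i$ is the kernel of $H^i(-C)\to H^i$. If this kernel had positive rank on $C$, then $C$ would lie in the support of $H^i$, and both $\cH^{i-1}(j^*X)$ and $\cH^i(j^*X)$ would have positive rank. So the kernel has finite length, and it vanishes by (i). This proves the first claim.

If $j^*H^i$ has finite length $d$, then the support of $H^i$ does not contain $C$. By (i), $H^i$ is zero or pure of dimension one. Moreover $d=c_1(H^i)\cdot C$, which is positive in the second case because $C$ is ample.
\end{proof}

\section{Partial silting objects of $\Db(S)$}\label{sec:silting}

In this section we prove Theorem~\ref{thm:D}(i). Fix a good curve $C$.

\begin{lemma}\label{lem:ff}
If $X\in\Db(S)$ is partial silting, then the map $\Hom^p(X,X)\to\Hom^p(j^*X,j^*X)$ is bijective for all $p\leq0$.
\end{lemma}

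\begin{proof}
Apply $\Hom(X,-)$ to the triangle $X\otimes\omega\to X\to j_*j^*X$, and note that $\Hom^q(X,X\otimes\omega)\cong\Hom^{2-q}(X,X)^*=0$ for $q\leq1$.
\end{proof}

\begin{proposition}\label{prop:indec}
An indecomposable partial silting object $X$ of $\Db(S)$ is a suspension of an exceptional sheaf $E$ such that $j^*E$ is a stable sheaf.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ff}, the ring $\End(j^*X)\cong\End(X)$ is local. So $j^*X$ is indecomposable, and after suspending we may assume that it is a sheaf. By Lemma~\ref{lem:restrict}(ii), $X$ is a sheaf too. Standard facts~\ref{facts:C}(1) give $\End(X)=\bC[t]/(t^m)$, and hence $\chi(X,X)=m$. It remains to prove that $m=1$. Suppose that $m\geq2$.

Let $Y$ be the cone of $t\colon X\to X$. As $X$ is partial silting, $\Hom(X,Y)\cong\End(X)/(t)=\bC$ and $\Hom^1(X,Y)=0$. The exact sequence
\[ \Hom(X,Y)\to\Hom^1(Y,Y)\to\Hom^1(X,Y) \]
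gives $e(Y)\leq1$. By Lemma~\ref{lem:restrict}(i), the sheaf $Q=X/tX=\cH^0(Y)$ has no non-zero subsheaf of finite length.

Now consider the periodic complex of sheaves
\[ X^\bullet=(\cdots\to X\xrightarrow{\ t\ }X\xrightarrow{t^{m-1}}X\xrightarrow{\ t\ }X\to\cdots). \]
Since $j^*X$ is a sheaf, the sequence $0\to X^\bullet(-C)\to X^\bullet\to X^\bullet|_C\to0$ is exact. Its last term is acyclic by Standard facts~\ref{facts:C}(1). So for $H=\ker(t^{m-1})/tX$ the natural map $H(-C)\to H$ is an isomorphism. The support of $H$ therefore misses the ample curve $C$, and is finite. As $H\subseteq Q$, we get $H=0$.

This says that the composite of the surjections
\[ Q\xrightarrow{\ t\ }tX/t^2X\xrightarrow{\ t\ }\cdots\xrightarrow{\ t\ }t^{m-1}X \]
is injective, so each is an isomorphism. Thus $[X]=m[Q]$ and $m=\chi(X,X)=m^2\chi(Q,Q)$, which is impossible for $m\geq2$.
\end{proof}

\begin{theorem}\label{thm:E1}
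The category $\Db(S)$ satisfies \textup{(E1)}.
\end{theorem}

\begin{proof}
Write the distinct indecomposable summands of a partial silting object as $X_i=\Sigma^{a_i}E_i$, with $E_i$ as in Proposition~\ref{prop:indec}, and let $\mu_i$ be the slope of $j^*E_i$. Number them so that the pairs $(a_i,\mu_i)$ increase weakly in the lexicographic order.

Suppose that $i>i'$ and $0\neq f\in\Hom^p(X_i,X_{i'})$. Then $p\leq0$, so by Lemma~\ref{lem:ff}, $j^*f$ is a non-zero element of $\Ext^{p+a_{i'}-a_i}(j^*E_i,j^*E_{i'})$. This forces $p=0$ and $a_i=a_{i'}$. Hence $\mu_i\geq\mu_{i'}$, and stability makes $j^*f$ invertible. Its inverse lifts to $S$ by Lemma~\ref{lem:ff}, so $X_i\cong X_{i'}$, a contradiction.
\end{proof}

\section{Stable t-structures in $\Db(S)$}\label{sec:stable}

In this section we prove Theorem~\ref{thm:D}(ii). Let $(\sU,\sV)$ be a stable t-structure in $\Db(S)$. Each $x\in S$ has a triangle
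\[ U_x\to\cO_x\to V_x \]
with $U_x\in\sU$ and $V_x\in\sV$. For $U\in\sU$ and $V\in\sV$ it induces isomorphisms
\begin{equation}\label{eq:adj}
\Hom^*(U,U_x)\cong\Hom^*(U,\cO_x),\qquad \Hom^*(V_x,V)\cong\Hom^*(\cO_x,V).
\end{equation}
If $x$ lies on a good curve $C$, adjunction and Serre duality then give
\begin{equation}\label{eq:end}
\begin{aligned}
\Hom^p(U_x,U_x)&\cong\Hom_C^p(j^*U_x,\cO_x),\\
\Hom^p(V_x,V_x)&\cong\Hom_C^{2-p}(j^*V_x,\cO_x)^*.
\end{aligned}
\end{equation}
The duality $\bD=\Sigma^2(-)^\vee$ fixes each $\cO_x$ and takes a line bundle on a $(-1)$-curve to a suspension of another. The pair $(\bD\sV,\bD\sU)$ is a stable t-structure with triangles $\bD V_x\to\cO_x\to\bD U_x$. This allows us to exchange the roles of $\sU$ and $\sV$.

\begin{triangles}
Let $C$ be a good curve. By Addington's theorem \cite[Proposition 2.1]{Addington}, in the form used in \cite[Section 3]{Pirozhkov}, the functor $j^*\colon\sU\to\Db(C)$ is spherical. Its twist is an autoequivalence $\Theta$ of $\Db(C)$ such that, for $x\in C$, the object $\Theta\cO_x$ is the cone of the composite $j^*U_x\to j^*j_*\cO_x\to\cO_x$. The cones of these two morphisms are $j^*V_x$ and $\Sigma^2\cO_x$. The octahedral axiom therefore gives triangles
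\begin{equation}\label{eq:triangles}
j^*U_x\to\cO_x\xrightarrow{\ \alpha\ }\Theta\cO_x,\qquad
j^*V_x\to\Theta\cO_x\xrightarrow{\ \beta\ }\Sigma^2\cO_x .
\end{equation}
\end{triangles}

\subsection{Subcategories with proper support}

Admissible subcategories supported on curves are studied in \cite{Pirozhkov,Pirozhkov2,Krishna}. In particular, \cite{Pirozhkov} classifies those supported on a $(-1)$-curve or on sections of a rational elliptic surface. Proposition~\ref{prop:support} is close to those results. We derive it directly from the following criterion, which will also handle singular conics.

\begin{lemma}\label{lem:line}
Let $x$ be a point of a good curve $C$. Suppose that $W\in\Db(S)$ satisfies $j^*W\cong\cO_x\oplus\Sigma^{-1}\cO_x$, and that $\Hom^*(W,W)\cong\Hom^*(W,\cO_x)$ as graded spaces. Then $W\cong L\oplus\Sigma^{-1}L$ for a line bundle $L$ on a $(-1)$-curve.
\end{lemma}

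\begin{proof}
By adjunction, $\Hom^p(W,W)$ has dimension $1,2,1$ for $p=-1,0,1$. By Lemma~\ref{lem:restrict}, the non-zero cohomology sheaves of $W$ are $H^0$ and $H^1$, and each $H^i$ is a torsion-free sheaf of rank one on an integral curve $D_i$ of degree one. We have
\[ 1\geq e(H^i)\geq1-\chi(H^i,H^i)=1+D_i^2, \]
so $D_i$ is a $(-1)$-curve and $H^i\cong\cO_{D_i}(a_i)$ for some $a_i$. The space $\Hom(H^1,H^0)\cong\Hom^{-1}(W,W)$ is one-dimensional, which forces $D_0=D_1$ and $a_0=a_1$. Thus $H^0\cong H^1$ is exceptional. In particular $\Ext^2(H^1,H^0)=0$, so the truncation triangle of $W$ splits.
\end{proof}

\begin{proposition}\label{prop:support}
Suppose that $\sU\neq0$ and that $\Hom^*(\sU,\cO_y)=0$ for some $y\in S$. Then $\sU$ contains a line bundle on a $(-1)$-curve.
\end{proposition}

\begin{proof}
The projection $G$ of a generator of $\Db(S)$ generates $\sU$. Its support $Z$ is a closed set which misses $y$ and contains the support of every object of $\sU$.

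Suppose that $Z$ is finite. Then $U\otimes\omega\cong U$ for all $U\in\sU$, so $\Hom^*(\sV,\sU)=0$ by Serre duality. The triangle decomposing $\cO_S$ therefore splits. Since $\cO_S$ has no non-zero summand with finite support, it lies in $\sV$. But then $\Hom^*(\cO_S,G)=0$, which is impossible for a non-zero complex with finite support.

So $Z$ contains a curve. Choose a good curve $C\not\subseteq Z$. As $C$ is ample, there is a point $x\in C\cap Z$. For $z\in C\setminus Z$ we have $U_z=0$, hence $\Theta\cO_z\cong\cO_z$. By Standard facts~\ref{facts:C}(2), also $\Theta\cO_x\cong\cO_x$. Now $U_x\neq0$ by \eqref{eq:adj}, so $j^*U_x\neq0$ by \eqref{eq:end}. The morphism $\alpha$ in \eqref{eq:triangles} must therefore vanish, and $j^*U_x\cong\cO_x\oplus\Sigma^{-1}\cO_x$. Apply Lemma~\ref{lem:line} to $U_x$.
\end{proof}

\begin{corollary}\label{cor:close}
Suppose that $\sU$ contains no line bundle on a $(-1)$-curve. If $\sP\subseteq\sU$ is admissible in $\Db(S)$ and contains $U_x$ for some $x\in S$, then $\sP=\sU$.
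\end{corollary}

\begin{proof}
Put $\sW=\sU\cap{}^\perp\sP$. Then $\sU=\sW*\sP$, and $(\sW,\sP*\sV)$ is a stable t-structure. By \eqref{eq:adj} we have $\Hom^*(\sW,\cO_x)=0$. Proposition~\ref{prop:support}, applied to this t-structure, gives $\sW=0$.
\end{proof}

\subsection{Projections of a general point}

\begin{lemma}\label{lem:general}
Let $x$ be a general point of a good curve $C$ and let $F$ be an indecomposable sheaf on $C$. Suppose that $X\in\Db(S)$ satisfies $e(X)\leq1$ and $j^*X\cong\cO_x\oplus\Sigma^qF$. Then $q=0$ and $F$ is a torsion sheaf.
\end{lemma}

\begin{proof}
If $q\neq0$, then $\cH^0(j^*X)\cong\cO_x$. By Lemma~\ref{lem:restrict}(ii), the support of $\cH^0(X)$ is a curve of degree one through $x$, different from $C$. This contradicts the choice of $x$. If $q=0$ and $F$ is locally free, then $e(\Sigma X^\vee)\leq1$ and $j^*(\Sigma X^\vee)\cong\cO_x\oplus\Sigma F^\vee$, which we have just excluded.
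\end{proof}

\begin{proposition}\label{prop:dichotomy}
Let $x$ be a general point of a good curve $C$, and suppose that neither $U_x$ nor $V_x$ is partial silting. Then there is an automorphism $\sigma$ of $C$ with $\Theta\cO_z\cong\Sigma\cO_{\sigma z}$ for all $z\in C$.
\end{proposition}

\begin{proof}
Since $\Theta$ is an equivalence, $\Theta\cO_x\cong\Sigma^pF$, where $F$ is a stable vector bundle or a skyscraper sheaf. By Standard facts~\ref{facts:C}(2), it suffices to prove that $p=1$ and $F$ is a skyscraper. Assume that this fails.

Suppose that $\alpha\in\Ext^p(\cO_x,F)$ is non-zero. Then either $p=0$ and $\alpha$ is invertible, or $p=1$ and $F$ is locally free. In the first case $j^*U_x=0$. In the second, $j^*U_x$ is a non-split extension of $\cO_x$ by $F$. It is then locally free, since a non-zero torsion subsheaf would split the extension. In both cases $U_x$ is partial silting by \eqref{eq:end}. Hence $\alpha=0$.

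Suppose that $\beta\in\Ext^{2-p}(F,\cO_x)$ is non-zero. Then $p=2$, and $j^*V_x\cong\Sigma^2F'$, where the kernel $F'$ of $F\to\cO_x$ is zero or locally free. So $V_x$ is partial silting by \eqref{eq:end}. Hence $\beta=0$.

Both triangles \eqref{eq:triangles} now split, which gives
\[ j^*U_x\cong\cO_x\oplus\Sigma^{p-1}F\cong j^*(\Sigma^{-1}V_x). \]
By \eqref{eq:end},
\[ e(U_x)=1+\dim\Ext^{2-p}_C(F,\cO_x),\qquad e(V_x)=1+\dim\Ext^{1-p}_C(F,\cO_x). \]
Both numbers exceed one only if $p=1$ and $F\cong\cO_x$, which we have excluded. So Lemma~\ref{lem:general} applies to $U_x$ or to $\Sigma^{-1}V_x$. It shows that $p=1$ and $F$ is a skyscraper, contrary to our assumption.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:E2}
The category $\Db(S)$ satisfies \textup{(E2)}. Equivalently, each of its admissible subcategories is generated by an exceptional collection.
\end{theorem}

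\begin{proof}
We use induction on the Picard rank of $S$. By Standard facts~\ref{facts:S}(6), it suffices to show that one of $\sU$ and $\sV$ is generated by an exceptional collection.

\emph{Step 1: reductions.} Suppose that $\sU$ contains a line bundle $L$ on a $(-1)$-curve. Then $(\sU\cap\thick(L)^\perp,\sV)$ is a stable t-structure in $\thick(L)^\perp\simeq\Db(S')$, and the induction hypothesis applies to $\sV$. The case $L\in\sV$ is dual. So we may assume:
\begin{enumerate}
\item[(A)] neither $\sU$ nor $\sV$ contains a line bundle on a $(-1)$-curve.
\end{enumerate}
If some $U_x$ is partial silting, then $\thick(U_x)$ is generated by an exceptional collection by Theorem~\ref{thm:E1}, and it equals $\sU$ by Corollary~\ref{cor:close}. The case of $V_x$ is dual. So we may also assume:
\begin{enumerate}
\item[(B)] none of the objects $U_x$ and $V_x$, for $x\in S$, is partial silting.
\end{enumerate}

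\emph{Step 2: a conic bundle.} The projection to $\sU$ is exact, so the class $[U_x]\in K_0(S)$ is independent of $x\in S$. Let $D$ be its first Chern class.

Let $C$ be any good curve. By (B), Proposition~\ref{prop:dichotomy} provides an automorphism $\sigma$ of $C$, and \eqref{eq:triangles} shows that $j^*U_z$ is an extension of $\cO_z$ by $\cO_{\sigma z}$. Taking determinants gives
\begin{equation}\label{eq:pencil}
z+\sigma z\sim D|_C\qquad\text{for all }z\in C.
\end{equation}
Thus $\sigma$ is an involution with four fixed points. If $z\neq\sigma z$, then \eqref{eq:triangles} gives
\begin{equation}\label{eq:two}
j^*U_z\cong\cO_z\oplus\cO_{\sigma z}\cong j^*(\Sigma^{-1}V_z).
\end{equation}
For such $z$, \eqref{eq:end} yields $e(U_z)=1$ and $\chi(U_z,U_z)=0$. By Lemma~\ref{lem:restrict}, $U_z$ is a pure sheaf of dimension one and $D$ has degree two. Moreover $D^2=-\chi(U_z,U_z)=0$.

If $z$ is also general, a component through $z$ of the support of $U_z$ has degree at least two, so the support cycle of $U_z$ is an integral curve. By Standard facts~\ref{facts:S}(3), $|D|$ defines a conic bundle $\pi\colon S\to\bP^1$, which does not depend on $C$. For every $z\neq\sigma z$, the support cycle of $U_z$ belongs to $|D|$, so it is the fibre through $z$. The morphism $U_z\to\cO_z$ is non-zero by \eqref{eq:adj}, so $\Sigma^{-1}V_z$ is its kernel.

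\emph{Step 3: there is no singular fibre.} Suppose that $D_1+D_2$ is a singular fibre, and let $z_i$ be the point where $D_i$ meets $C$. Since $C$ is good, $z_1\notin D_2$ and $z_2\notin D_1$. By \eqref{eq:pencil}, $\sigma$ interchanges $z_1$ and $z_2$.

By \eqref{eq:adj} and \eqref{eq:two}, there is a morphism $f\colon U_{z_1}\to U_{z_2}$ whose composite with $U_{z_2}\to\cO_{z_2}$ is non-zero. Then $j^*f$ is an endomorphism of $\cO_{z_1}\oplus\cO_{z_2}$ which is invertible on the second summand. Complete $f$ to a triangle $W\to U_{z_1}\to U_{z_2}$ in $\sU$. The object $j^*W$ is either zero or $\cO_{z_1}\oplus\Sigma^{-1}\cO_{z_1}$. Hence $\Hom^*(W,U_{z_2})\cong\Hom^*(W,\cO_{z_2})=0$, and so
\[ \Hom^*(W,W)\cong\Hom^*(W,U_{z_1})\cong\Hom^*(W,\cO_{z_1}). \]
Lemma~\ref{lem:line} and (A) exclude the second possibility for $j^*W$. Thus $j^*W=0$, and the displayed formula gives $W=0$. We have proved that $U_{z_1}\cong U_{z_2}$.

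By \eqref{eq:two} we also have $j^*\bD V_{z_i}\cong\cO_{z_1}\oplus\cO_{z_2}$. The same argument therefore applies to $(\bD\sV,\bD\sU)$ and gives $V_{z_1}\cong V_{z_2}$.

We now have a sheaf $U$ supported on $D_1\cup D_2$ and surjections $U\to\cO_{z_i}$ with isomorphic kernels $N_1\cong N_2$. For a coherent sheaf $N$, let $\Gamma N$ be its largest subsheaf supported on $D_1$. Then $\Gamma N_i$ is the kernel of $\Gamma U\to\cO_{z_i}$. This map is zero for $i=2$, because $z_2\notin D_1$. It is surjective for $i=1$, because $\Gamma U=U$ near $z_1$. So $\Gamma N_1$ and $\Gamma N_2$ have different Euler characteristics, a contradiction.

\emph{Step 4: the ruled case.} By Step 3, $\pi$ is a $\bP^1$-bundle. Thus $K_S^2=8$ and $-K_S$ is very ample. Each fibre $F$ meets some good curve in two distinct points, which by \eqref{eq:pencil} have the form $z,\sigma z$. By Step 2, $U_z$ is a line bundle on $F$. Its degree is determined by $[U_z]$, so it is independent of $F$. Choose a line bundle $L$ on $S$ with this degree on the fibres. Then for every $t\in\bP^1$ the sheaf $L\otimes\pi^*\cO_t$ has the form $U_z$.

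For $V\in\sV$ it follows that
\[ \Hom^*(\cO_t,\pi_*(L^{-1}\otimes V))\cong\Hom^*(L\otimes\pi^*\cO_t,V)=0\qquad\text{for all }t, \]
so $\pi_*(L^{-1}\otimes V)=0$. The subcategory $\sP=L\otimes\pi^*\Db(\bP^1)$ therefore lies in ${}^\perp\sV=\sU$. It is generated by the exceptional pair $(L,L\otimes\pi^*\cO(1))$ and contains some $U_z$. Corollary~\ref{cor:close} gives $\sU=\sP$.
\end{proof}

\begin{corollary}
Every semiorthogonal decomposition of $\Db(S)$ can be refined to a full exceptional collection. Every partial silting object of $\Db(S)$ is a direct summand of a silting object.
\end{corollary}

\begin{proof}
The first claim is Lemma~\ref{lem:E}(ii). For the second, order the indecomposable summands into an exceptional collection and append an exceptional collection generating its left orthogonal. Then replace the new members, from left to right, by sufficiently high suspensions.
\end{proof}

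Both statements fail for Krah's surface; see \cite{Krah} and \cite{Kalck}.

\section{Classification of co-slicings}\label{sec:coslicings}

We first complete the verification of (E1) and (E2). As noted in the introduction, cases (b) and (c) are not new.

\begin{proposition}\label{prop:cases}
Each category in the list \textup{(a)--(c)} satisfies \textup{(E1)} and \textup{(E2)}.
\end{proposition}

\begin{proof}
Case (a) is Theorems~\ref{thm:E1} and \ref{thm:E2}. In cases (b) and (c) every complex is the sum of its suspended cohomology objects. A partial silting object thus has the form $\bigoplus_a\Sigma^aM_a$, with $\Ext^1(M_a,M_a)=0$ and $\Hom^*(M_a,M_b)=0$ for $a>b$. In an Ext-finite hereditary category, the distinct indecomposable summands of an object without self-extensions can be ordered into an exceptional collection. This is the lemma of Happel and Ringel \cite[Lemma 4.1 and Corollary 4.2]{HR}; see also \cite[Section 3]{AI}. So (E1) holds.

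For (E2) in case (b), let $\Lambda$ be the algebra and let $U\to\Lambda\to V$ be its triangle for a stable t-structure $(\sU,\sV)$. For $p>0$, the module $H^p(V)\cong H^{p+1}(U)$ lies in $\sU\cap\sV=0$. Hence $\Hom^p(V,V)\cong\Hom^p(\Lambda,V)=0$. Since $V$ generates $\sV$, (E1) shows that $\sV$ is generated by an exceptional collection. The claim for $\sU$ follows by $\bK$-duality.

In case (c), the category has a full exceptional collection, so the terms of a stable t-structure are admissible \cite{BK}. Every admissible subcategory on a weighted projective line is generated by an exceptional collection \cite[Section 8]{Elagin}.
\end{proof}

From now on, except in Section~\ref{sec:sharp}, $\sT$ is any category as in Section~\ref{sec:prelim} which satisfies (E1) and (E2), and $n$ is the rank of $K_0(\sT)$.

\begin{definition}\label{def:exceptional}
Let $(E_1,\dots,E_n)$ be a full exceptional collection. Put $\cE=\bZ\times\{1,\dots,n\}$ and $\eta(p,i)=(p+1,i)$. A linear order on $\cE$ is \emph{compatible} if $\eta$ preserves it, $\eta(\epsilon)>\epsilon$ for all $\epsilon\in\cE$, and
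\[ (p,i)<(p',i')\quad\Longrightarrow\quad\Hom(\Sigma^pE_i,\Sigma^{p'}E_{i'})=0 . \]
For a compatible order, the subcategories $\cQ(p,i)=\add(\Sigma^pE_i)$ form a co-slicing by Lemma~\ref{lem:sort}. We call it an \emph{exceptional co-slicing}.
\end{definition}

For the Kronecker algebra these are the exceptional co-slicings of \cite[Section 5]{JP}. The next result contains Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:coslicings}
Every essential co-slicing $(\Phi,\cR)$ of $\sT$ is coarser than an exceptional one. If its automorphism $\lambda$ has no fixed point, then its indecomposable semistable objects are exactly the (de)suspensions of the members of a full exceptional collection.
\end{theorem}

\begin{proof}
For $I\subseteq\Phi$ with $\lambda(I)=I$, the iterated extensions of objects of the $\cR(\phi)$, $\phi\in I$, form a triangulated subcategory $\sT_I$. A partition of $\Phi$ into non-empty subsets $I_1<\dots<I_m$ of this kind gives a semiorthogonal decomposition
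\begin{equation}\label{eq:blocks}
\sT=\sT_{I_1}*\dots*\sT_{I_m}
\end{equation}
with non-zero terms. By Lemma~\ref{lem:E}(ii), $m\leq n$.

Declare $\phi$ and $\psi$ equivalent if $\lambda^{-p}(\phi)\leq\psi\leq\lambda^p(\phi)$ for some $p\geq0$. The equivalence classes are $\lambda$-invariant intervals, so there are at most $n$ of them. Take \eqref{eq:blocks} to be the decomposition given by these classes. For each class $I$, we find an exceptional collection of semistable objects which generates $\sT_I$.

If $I$ contains a fixed point $\phi$, then $I=\{\phi\}$ and $\sT_I=\cR(\phi)$, so Lemma~\ref{lem:E}(ii) provides the collection. Otherwise choose $\phi_0\in I$ and put $J=\{\phi\mid\phi_0<\phi\leq\lambda(\phi_0)\}$. Then $I$ is the disjoint union of the sets $\lambda^p(J)$, $p\in\bZ$. For $\phi,\psi\in J$ and $p>0$ we have $\phi<\lambda^p(\psi)$. So $\add(\bigcup_{\phi\in J}\cR(\phi))$ is partial silting, and Lemma~\ref{lem:E}(i) orders its indecomposable objects into the required collection.

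Concatenating the collections for $I_m,\dots,I_1$, in this order, gives a full exceptional collection $(E_1,\dots,E_n)$. Let $\phi_i$ be the phase of $E_i$, and define $r\colon\cE\to\Phi$ by $r(p,i)=\lambda^p(\phi_i)$. Then $r\eta=\lambda r$. For both kinds of class, the construction gives
\[ \cR(\phi)=\Big(\bigcup_{r(p,i)=\phi}\add(\Sigma^pE_i)\Big)^+ . \]
In particular, $r$ is surjective.

Order $\cE$ by comparing the triples $(r(p,i),-i,p)$ lexicographically. Then $r$ is weakly increasing, $\eta$ preserves the order, and $\eta(\epsilon)>\epsilon$. If $(p,i)<(p',i')$, then either $r(p,i)<r(p',i')$, or $i>i'$, or $i=i'$ and $p<p'$. In each case $\Hom(\Sigma^pE_i,\Sigma^{p'}E_{i'})=0$. So the order is compatible, which proves the first claim. If $\lambda$ has no fixed point, only classes of the second kind occur, and the second claim follows.
\end{proof}

\section{Classification of co-t-structures}\label{sec:cot}

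\subsection{The families of co-t-structures}\label{sec:families}

Let $(E_1,\dots,E_n)$, $k$, $l$ and $(\sX,\sC,\sY)$ be as in Theorem~\ref{thm:B}. We call $(\sX,\sC,\sY)$ an \emph{exceptional triple of type $(k,l)$}. Every type occurs, because suitable suspensions of the members of an exceptional collection have partial silting sum.

Order $\cE$ by attaching to $(p,i)$ the triple
\[
(1,-i,p)\ \text{ if } i>l,\qquad (2,p,-i)\ \text{ if } k<i\leq l,\qquad (3,-i,p)\ \text{ if } i\leq k,
\]
and comparing lexicographically. If $(p,i)<(p',i')$, then either $i>i'$, or $p<p'$ and $i=i'$, or $p<p'$ and $E_i,E_{i'}\in\sC$. So the order is compatible. Let $\cE_-$ consist of the pairs with $i>l$, together with those with $k<i\leq l$ and $p\leq0$. This is an initial segment of $\cE$, and the co-t-structure it induces is \eqref{eq:AB}.

\subsection{The classification}

The following result contains Theorem~\ref{thm:B}.

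\begin{theorem}\label{thm:all}
Formula \eqref{eq:AB} is a bijection from exceptional triples to co-t-structures in $\sT$, with inverse
\begin{equation}\label{eq:inverse}
(\sA,\sB)\longmapsto\Big(\bigcap_p\Sigma^p\sA,\ \ \sA\cap\Sigma^{-1}\sB,\ \ \bigcap_p\Sigma^p\sB\Big).
\end{equation}
In particular, every co-t-structure is induced by an exceptional co-slicing. A co-t-structure of type $(k,l)$ is bounded below if and only if $k=0$, bounded above if and only if $l=n$, and stable if and only if $k=l$.
\end{theorem}

\begin{proof}
Let $(\sA,\sB)$ be a co-t-structure and $(\sX,\sC,\sY)$ its image under \eqref{eq:inverse}. By Lemma~\ref{lem:E}(i), $\sC$ is the additive closure of an exceptional collection, so $\sM=\thick(\sC)$ is admissible. Proposition~\ref{prop:three} gives a semiorthogonal decomposition $\sT=\sX*\sM*\sY$. By Lemma~\ref{lem:E}(ii), $\sX$ and $\sY$ are generated by exceptional collections. Concatenating the collections for $\sY$, $\sC$ and $\sX$ shows that the triple is exceptional. The co-t-structure $(\sA',\sB')$ which it defines satisfies $\sA'\subseteq\sA$ and $\sB'\subseteq\sB$. Taking orthogonals gives the opposite inclusions.

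Conversely, start with an exceptional triple $(\sX,\sC,\sY)$, and let $(\sX',\sC',\sY')$ be the result of applying \eqref{eq:AB} and then \eqref{eq:inverse}. Clearly $\sX\subseteq\sX'$, $\sC\subseteq\sC'$ and $\sY\subseteq\sY'$. Both triples give semiorthogonal decompositions, so \eqref{eq:orth} yields $\sX=\sX'$, $\sY=\sY'$ and $\thick(\sC)=\thick(\sC')$. The number of indecomposable objects in each of $\sC$ and $\sC'$ is the rank of the Grothendieck group of this last category. Hence $\sC=\sC'$.

If $\sY=0$, then $\sT=\sX*\sM\subseteq\bigcup_p\Sigma^p\sA$. If $\sT=\bigcup_p\Sigma^p\sA$, then $\Hom(\sT,\sY)=0$, so $\sY=0$. Boundedness above is dual. Finally, $\sC=0$ gives $(\sA,\sB)=(\sX,\sY)$, which is stable, and a stable t-structure has co-heart $\sA\cap\sB=0$.
\end{proof}

\subsection{Surfaces with a $(-2)$-curve}\label{sec:sharp}

If $-K_S$ is nef and big but not ample, then $S$ is rational and contains a $(-2)$-curve. So the next proposition shows that, among weak del Pezzo surfaces, Theorem~\ref{thm:B} holds exactly for the del Pezzo surfaces. The bundle in the proof is a universal extension in the sense of Hille and Perling \cite{HP}, and the co-t-structure is that of \cite[Section 3]{IY}.

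\begin{proposition}
Let $S$ be a smooth complex projective rational surface containing a smooth rational curve $D$ with $D^2=-2$. Then $\Db(S)$ has a co-t-structure which is not induced by any exceptional co-slicing.
\end{proposition}

\begin{proof}
The bundle $\cO_S(-D)$ has no cohomology, while $\cO_S(D)$ has $h^0=h^1=1$ and $h^2=0$. Let $0\to\cO_S(D)\to P\to\cO_S\to0$ be the non-split extension. Both $\Hom^*(\cO_S,P)$ and $\Hom^*(\cO_S(D),P)$ are one-dimensional and lie in degree zero. So $P$ is partial silting and $\dim\End(P)=2$. The composite $P\to\cO_S\to\cO_S(D)\to P$ is non-zero and nilpotent. Hence $P$ is indecomposable and not exceptional.

Put $\sA=(\bigcup_{p\leq0}\add(\Sigma^pP))^+$ and $\sB=\sA^\perp$. Given $X\notin\sB$, let $p\leq0$ be minimal with $\Hom(\Sigma^pP,X)\neq0$. The cone $X'$ of the evaluation map $\Hom(\Sigma^pP,X)\otimes\Sigma^pP\to X$ satisfies $\Hom(\Sigma^qP,X')=0$ for all $q\leq p$. Iterating shows that $X\in\sA*\sB$. So $(\sA,\sB)$ is a co-t-structure, and its co-heart contains $P$.

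Suppose that it is induced by a co-slicing $(\Phi,\cQ)$ and a partition $\Phi_-\sqcup\Phi_+$. Then $P$ is a summand of an iterated extension $Y$ of objects with phases in $\Phi_-$. Lemma~\ref{lem:sort} gives a triangle $Y'\to Y\to Y''$ in which $Y'\in\Sigma^{-1}\sA$ and $Y''$ is an iterated extension of objects with phases in $J=\Phi_-\cap\lambda^{-1}(\Phi_+)$. Since $\phi<\lambda(\psi)$ for $\phi,\psi\in J$, these extensions split. As $\Hom(Y',P)=0$, the projection $Y\to P$ factors through $Y''$. So $P$ is a summand of $Y''$, and is therefore semistable. The co-slicing cannot be exceptional.
\end{proof}

\section{The co-stability manifold}\label{sec:manifold}

\subsection{Co-stability conditions}

We recall the definitions from \cite{Costability}. Here co-slicings have $\Phi=\bR$ and $\lambda(\phi)=\phi+1$. Such a co-slicing satisfies \emph{condition} (S) if there is no non-zero morphism between non-isomorphic indecomposable objects of the same phase. A \emph{co-stability condition} is a pair $(Z,\cQ)$ of a homomorphism $Z\colon K_0(\sT)\to\bC$ and a co-slicing, such that $Z(X)\in\bR_{>0}\exp(\mathrm{i}\pi\phi)$ for all $0\neq X\in\cQ(\phi)$.

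The space $\Costab(\sT)$ consists of the co-stability conditions satisfying (S). It is topologised by the usual topology for $Z$ together with the metric
\[
d(\cQ,\cR)=\inf\Big\{\epsilon>0\ \Big|\ \cQ(\phi)\subseteq\Big(\bigcup_{|\psi-\phi|\leq\epsilon}\cR(\psi)\Big)^+\text{ for all }\phi\Big\}.
\]

\subsection{The co-stability manifold of $\sT$}

Identify two full exceptional collections if their members agree up to order, isomorphism and (de)suspension, and let $\mathrm{Exc}(\sT)$ be a set of representatives. For $\bE=(E_1,\dots,E_n)\in\mathrm{Exc}(\sT)$, put
\[
\Omega(\bE)=\{\phi\in\bR^n\mid\phi_i>\phi_{i'}+p\text{ whenever }i\neq i'\text{ and }\Hom^p(E_i,E_{i'})\neq0\}.
\]
There are finitely many inequalities, and all have $i<i'$. So $\Omega(\bE)$ is open, convex and non-empty. The parametrisation below extends that of \cite[Section 8]{JP} and proves Theorem~\ref{thm:C}.

\begin{theorem}
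There is a homeomorphism
\[ f\colon\coprod_{\bE\in\mathrm{Exc}(\sT)}\Omega(\bE)\times\bR_{>0}^n\longrightarrow\Costab(\sT). \]
Each piece on the left is homeomorphic to $\bC^n$. For a del Pezzo surface, $\mathrm{Exc}(\sT)$ is countably infinite.
\end{theorem}

\begin{proof}
Given $(\phi,m)\in\Omega(\bE)\times\bR^n_{>0}$, define $f(\phi,m)=(Z,\cQ_\phi)$ by
\[ \cQ_\phi(\psi)=\add(\Sigma^pE_i\mid\phi_i+p=\psi),\qquad Z(E_i)=m_i\exp(\mathrm{i}\pi\phi_i). \]
This determines $Z$, since the classes $[E_i]$ form a basis. The inequalities defining $\Omega(\bE)$ are equivalent to Definition~\ref{def:coslicing}(2) together with (S). They imply that extensions within each $\cQ_\phi(\psi)$ split, and Lemma~\ref{lem:sort} supplies Definition~\ref{def:coslicing}(3). So $f$ is well defined.

The indecomposable semistable objects, their phases and $Z$ determine $\bE$, $\phi$ and $m$, so $f$ is injective. It is surjective by the second claim of Theorem~\ref{thm:coslicings}, applied after discarding the zero co-slices. It is continuous because $d(\cQ_\phi,\cQ_{\phi'})\leq\max_i|\phi_i-\phi_i'|$ for $\phi,\phi'\in\Omega(\bE)$.

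Now let $(Z',\cR)\in\Costab(\sT)$ satisfy $d(\cQ_\phi,\cR)<\epsilon<\frac12$. Extensions split between $\cR$-semistable objects whose phases lie in an interval of length $2\epsilon$. Hence each $E_i$, being indecomposable, is $\cR$-semistable with phase within $\epsilon$ of $\phi_i$. Up to (de)suspension, $\cR$ has exactly $n$ indecomposable semistable objects, so $(Z',\cR)$ comes from the same $\bE$. This shows that the image of each piece is open and that $\phi$ depends continuously on the point of that image. So does $m_i=|Z(E_i)|$. Thus $f$ is a homeomorphism.

Each piece is a non-empty convex open subset of $\bR^{2n}$, hence homeomorphic to $\bC^n$. On a del Pezzo surface, Standard facts~\ref{facts:S}(6) show that $\mathrm{Exc}(\sT)$ is countable. They also show that it is infinite, because each of the infinitely many line bundles belongs to a full exceptional collection.
\end{proof}

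\end{document}
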